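\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\boldsymbol\omega}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Non-real numbers with prescribed Mahler exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

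\begin{abstract}
Mahler classified the complex numbers $\xi$ by a sequence of exponents $w_n(\xi)$, which measure how small integer polynomials of degree at most $n$ can be at $\xi$. We determine which sequences occur off the real line. A sequence $(\omega_n)_{n\ge2}$ is the sequence of exponents of a non-real transcendental number if and only if it is non-decreasing and $\omega_n\ge (n-1)/2$ for all $n$. For every such sequence, the non-real numbers whose Mahler and Koksma exponents both equal $\omega_n$ in each degree $n$ form a set of Hausdorff dimension
$$\inf_{n\ge2}\frac{n+1}{\omega_n+1}.$$
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The height $H(P)$ of a polynomial $P$ is the largest modulus of its coefficients. The height $H(\alpha)$ of an algebraic number $\alpha$ is the height of its minimal polynomial $P_\alpha$ over $\Z$. For a transcendental number $\xi\in\C$, Mahler \cite{Ma} defined $w_n(\xi)$ as the supremum of those $w$ for which
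$$|P(\xi)|\le H(P)^{-w}$$
has infinitely many solutions $P\in\Z[X]$ of degree at most $n$. Koksma's exponent $w_n^*(\xi)$ \cite{Kok} is the supremum of those $w$ for which
$$|\xi-\alpha|\le H(\alpha)^{-w-1}$$
has infinitely many algebraic solutions $\alpha$ of degree at most $n$. The mean value inequality gives $w_n^*(\xi)\le w_n(\xi)$. One calls $\xi$ an $S$-number if $\limsup w_n(\xi)/n$ is finite, a $U$-number if some $w_n(\xi)$ is infinite, and a $T$-number otherwise. See \cite{AB,Bu} for accounts of this classification.

If $\xi$ is not real, degree one carries no information. The definition and the box principle give
\begin{equation}\label{nec}
w_2(\xi)\le w_3(\xi)\le\cdots\qquad\text{and}\qquad w_n(\xi)\ge\frac{n-1}2 .
\end{equation}
Mahler conjectured that the last inequality is an equality almost everywhere, and Sprind\v zuk proved this.

\begin{thm}[Sprind\v zuk, \cite{Sp}]\label{Spr}
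Almost every $\xi\in\C$ satisfies $w_n(\xi)=(n-1)/2$ for all $n\ge2$.
\end{thm}

The inverse problem asks which sequences of exponents occur. For a single degree it can be attacked by Hausdorff dimension. This was done on the real line by Baker and Schmidt \cite{BS} and by Bernik \cite{Be}, and the complex analogues are discussed in \cite[Chapter 9]{Bu}. Controlling all degrees at once is much harder. Even the existence of $T$-numbers was unknown for more than thirty years, until Schmidt \cite{Sc} constructed them. Refinements of his construction lead to the following statement.

\begin{thm}[Schmidt, R.~C.~Baker, \cite{Sc,Ba}; see {\cite[Chapter 7]{Bu}}]\label{SB}
Let $(\omega_n)_{n\ge1}$ be non-decreasing, with $\omega_n>n^3+2n^2+5n+1$ for all $n$. Then some real number $\xi$ satisfies $w_n(\xi)=w_n^*(\xi)=\omega_n$ for all $n$.
\end{thm}

The Main Problem of \cite[Chapter 3]{Bu}, stated there for real numbers, asks whether the elementary inequalities between the exponents are the only restrictions. In this paper we consider the inverse problem for non-real numbers. Translating a real number by $i$ preserves its class, but it does not determine its exponents. As far as we know, not even an analogue of Theorem \ref{SB} has been published for non-real numbers.

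These numbers also present an obstruction with no real counterpart. If $\xi$ is purely imaginary, then $\xi^2$ is real, so $w_n(\xi)\ge n/2$ for even $n$. More generally, $w_n(\xi)$ exceeds its typical value whenever a large rational space of polynomials takes its values at $\xi$ on one real line. Bugeaud and Evertse \cite{BE} studied this phenomenon for algebraic $\xi$. A construction has to avoid all such spaces at all scales.

Call a sequence $\bw=(\omega_n)_{n\ge2}$ in $\R\cup\{\infty\}$ \emph{admissible} if it is non-decreasing and $\omega_n\ge(n-1)/2$ for all $n$. Put
$$\cE(\bw)=\big\{\xi\in\C\setminus\R\ \text{transcendental}\colon\ w_n(\xi)=w_n^*(\xi)=\omega_n\text{ for all }n\ge2\big\}.$$
Our first result shows that \eqref{nec} is the only restriction.

\begin{thm}\label{thm1}
If $\bw$ is admissible, then every open disc contains uncountably many points of $\cE(\bw)$. Hence the sequences $(w_n(\xi))_{n\ge2}$ of the non-real transcendental numbers are exactly the admissible sequences.
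\end{thm}

The second gives the size of each of these sets.

\begin{thm}\label{thm2}
If $\bw$ is admissible, then, with the convention $1/\infty=0$,
$$\dim_H\cE(\bw)=\inf_{n\ge2}\frac{n+1}{\omega_n+1}.$$
\end{thm}

Some comments on the statements and on the method are in order.
\begin{itemize}
\item Take $\omega_n=\tau(n+1)-1$. For each $\tau\ge1/2$ we get a set of dimension $1/\tau$ of non-real $S$-numbers with $\lim w_n(\xi)/n=\tau$. The choices $\omega_n=n\log(n+1)$, $n^\tau$ with $\tau>1$, and $2^n$ give non-real $T$-numbers for which $\lim\log w_n(\xi)/\log n$ is any prescribed element of $[1,\infty]$. Theorem \ref{SB} reaches only values in $[3,\infty]$.

\item We do not treat real numbers, nor the finer problem of prescribing $w_n(\xi)\ne w_n^*(\xi)$.

\item The main step is Proposition \ref{main}. It provides a well distributed family of algebraic numbers of a given degree which obey Theorem \ref{Spr}, in several degrees at once and with uniform constants, up to any fixed power of their height. We obtain them by specializing algebraic functions. The obstruction described above is dealt with in Lemma \ref{star}.

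\item Several ingredients are borrowed. Differentiation with respect to the base point, in Lemma \ref{zero}, is a form of the Wronskian method of Kolchin and Osgood \cite{Kol,Os}. The comparison of a space $\Gamma$ with $X\Gamma$ is used in \cite{BE} to bound dimensions, and we use it to bound heights. Specializing auxiliary polynomials near a point of a curve goes back to Siegel; compare \cite{Bo}. Lemma \ref{transfer} rests on the theorem of Kleinbock and Margulis \cite{KM}. Its reduction from sublattices to single vectors is in the spirit of results on affine subspaces such as \cite{Hu}.
\end{itemize}

\medskip
\noindent\textbf{Notation.} We write $\cP_n$ for the set of non-zero integer polynomials of degree at most $n$, $B(z,r)$ for a closed disc, $\cL$ for planar Lebesgue measure, and $x^+=\max\{x,0\}$. The relation $f\ll g$ means $f\le Cg$ for a constant $C$ whose dependence is specified in each proof, and $f\asymp g$ means $f\ll g\ll f$.

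\section{Preliminaries}

\subsection{Polynomials on discs}
For a disc $U=B(z_0,\rho)$ put $\|P\|_U=\max_{z\in U}|P(z)|$. For polynomials of bounded degree, $\|P\|_U$ is comparable to the height of $P(z_0+\rho X)$, and
\begin{equation}\label{mult}
H(PR)\asymp H(P)H(R),\qquad \|PR\|_U\asymp\|P\|_U\|R\|_U .
\end{equation}
The constants depend only on the degrees. For $v>0$ define
$$\gamma_{n,v}(z)=\inf_{P\in\cP_n}|P(z)|\,H(P)^v .$$
The sets $\{\gamma_{n,v}\ge c\}$ are closed. If $\xi$ is transcendental, then $\gamma_{n,v}(\xi)>0$ implies $w_n(\xi)\le v$, and $w_n(\xi)<v$ implies $\gamma_{n,v}(\xi)>0$.

\subsection{Quantitative non-divergence}
Let $(q_z)_{z\in\C}$ be positive definite quadratic forms on $\R^d$ whose coefficients are polynomials of degree at most $l$ in $\re z$ and $\im z$. For a non-zero subgroup $\Lambda\subset\Z^d$, let $f_\Lambda(z)$ be the Gram determinant of a basis of $\Lambda$ with respect to $q_z$. The next lemma is \cite[Theorem 5.2]{KM}, applied to the square root of the matrix of $q_z$. The goodness hypothesis of that theorem holds for polynomials by \cite[Section 3]{BKM}.

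\begin{lem}[Kleinbock--Margulis, \cite{KM}]\label{KM}
For $c>0$ there are $C,\vartheta>0$, depending only on $d,l,c$, with the following property. If $U$ is a disc and $\max_Uf_\Lambda\ge c$ for all $\Lambda$, then for every $\delta>0$,
$$\cL\{z\in U\colon q_z(x)<\delta\text{ for some }x\in\Z^d\setminus\{0\}\}\le C\delta^\vartheta\cL(U).$$
\end{lem}

In our setting it is enough to check the hypothesis on single polynomials. The reason is that a holomorphic function which is nearly real on a disc is nearly constant.

\begin{lem}\label{transfer}
Let $n\ge2$, $v'>v\ge(n-1)/2$ and $c,\delta>0$. There is $c'>0$, depending only on these numbers, with the following property. If a disc $U$ satisfies $\|P\|_U\ge cH(P)^{-v}$ for all $P\in\cP_n$, then
$$\cL\{z\in U\colon\gamma_{n,v'}(z)<c'\}\le\delta\cL(U).$$
\end{lem}

\begin{proof}
Implied constants depend only on $n,v,v',c,\delta$. Let $\|P\|$ be the Euclidean norm of the coefficients of $P$. For $T\ge1$ consider, on real polynomials of degree at most $n$, the forms
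$$q_z(P)=T^{-2}\|P\|^2+T^{2v}|P(z)|^2 .$$
We first show that $\max_Uf_\Lambda\gg1$ for every $\Lambda$, uniformly in $T$.

Let $\Lambda$ have rank $r$ and covolume $V$ with respect to $\|\cdot\|$. Write $U=B(z_0,\rho)$, and let $p(P)\in\C^{n+1}$ be the coefficient vector of $P(z_0+\rho X)$. Choose an orthonormal basis $P_1,\dots,P_r$ of the real span of $\Lambda$ which is also orthogonal for the real quadratic form $|p(P)|^2$. Put $p_j=p(P_j)$ and $s_j=|p_j|$, ordered so that $s_1\ge s_2\ge\cdots$. If $r=1$, put $s_2=0$. By the Cauchy--Binet formula,
$$f_\Lambda(z)=V^2T^{-2r}\Big(1+T^{2v+2}\sum_j|P_j(z)|^2+T^{4v+4}\sum_{j<l}\big(\im P_j(z)\overline{P_l(z)}\big)^2\Big).$$
If $r\ge2$, then $2i\im(P_1\overline{P_2})(z_0+\rho y)$ is a polynomial in $y,\bar y$ with coefficient matrix $p_1p_2^*-p_2p_1^*$. Since $p_1^*p_2$ is purely imaginary, the squared Hilbert--Schmidt norm of this matrix is
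$$2s_1^2s_2^2-2\re\big((p_1^*p_2)^2\big)\ge2s_1^2s_2^2 .$$
By equivalence of norms, it follows that
\begin{equation}\label{cov}
\max_Uf_\Lambda^{1/2}\gg VT^{-r}\max\{1,\ T^{v+1}s_1,\ T^{2v+2}s_1s_2\}.
\end{equation}

Let $Z=\min\{T,s_2^{-1/(v+1)}\}$. By hypothesis, $Z^{-2}\|P\|^2+Z^{2v}|p(P)|^2\gg1$ for all non-zero $P\in\Lambda$. As $Z^{v+1}s_j\le1$ for $j\ge2$, Minkowski's theorem gives
$$VZ^{-r}\max\{1,Z^{v+1}s_1\}\gg1 .$$
If $Z=T$, the right side of \eqref{cov} is therefore $\gg1$. If $Z<T$, then $Z^{v+1}s_2=1$, and the last inequality reads $VZ^{2v+2-r}s_1s_2\gg1$. Since $2v+2\ge n+1\ge r$, we may replace $Z$ by $T$, and the same conclusion follows.

Choose $\eta\in(0,1)$ with $(v+\eta)/(1-\eta)\le v'$. Apply Lemma \ref{KM} for $T=1,2,4,\dots$ with threshold $\delta_0T^{-2\eta}$. If $\delta_0$ is small, the exceptional sets have total measure at most $\delta\cL(U)$. Let $z\in U$ lie outside them and let $P\in\cP_n$. Take the least such $T$ with $T^{-2}\|P\|^2\le\delta_0T^{-2\eta}/2$. Then $T\ll H(P)^{1/(1-\eta)}$ and $|P(z)|\gg T^{-v-\eta}\gg H(P)^{-v'}$.
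\end{proof}

\subsection{Heights over a function field}
Let $\KK=\C(t)$, and identify the space $\KK[X]_{\le n}$ of polynomials of degree at most $n$ with $\KK^{n+1}$. The height $\hgt\Gamma$ of a subspace $\Gamma$ is the largest degree of its Pl\"ucker coordinates, written as coprime polynomials in $t$. The zero subspace has height $0$. A hyperplane has the same height as the coefficient vector of its equation.

\begin{lem}\label{heights}
Let $\Gamma,\Gamma'$ be subspaces of $\KK[X]_{\le n}$.
\begin{itemize}
\item[\rm(1)] $\Gamma$ has a basis $Q_1,\dots,Q_r\in\C[t,X]$ with coprime maximal minors and with $\sum_j\deg_tQ_j=\hgt\Gamma$.
\item[\rm(2)] $\hgt(\Gamma\cap\Gamma')+\hgt(\Gamma+\Gamma')\le\hgt\Gamma+\hgt\Gamma'$.
\end{itemize}
\end{lem}

Both facts are classical. The first is the existence of minimal bases \cite{Fo}. For the second, $-\hgt\Gamma$ is the degree of the subbundle $\mathcal G$ that $\Gamma$ defines in the trivial bundle on $\mathbb P^1$. The degree is additive in the exact sequence $0\to\mathcal G\cap\mathcal G'\to\mathcal G\oplus\mathcal G'\to\mathcal G+\mathcal G'\to0$, and saturating the last term does not lower its degree.

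\section{Proof of Theorem \ref{thm1}}

The proof has three parts. We prove an interpolation result for two branches of a generic algebraic function, specialize it to produce algebraic numbers, and build a Cantor set around these numbers.

\subsection{Interpolation along two branches}
Fix integers $k,n\ge2$, $h\ge1$ and an even integer $D\ge2$. Put
\begin{equation}\label{SM}
\sigma=(n+1-k)^+,\qquad S=(n+1)h-\sigma(h-D)^+,\qquad M=\lfloor S/2\rfloor .
\end{equation}
Let $V(h)$ be the space of $P\in\C[t,X]$ with $\deg_tP\le h$ and $\deg_XP\le n$.

Let $\mathcal V$ be the space of $F\in\C[t,X]$ such that $\deg_tF\le D$, $\deg_XF\le k$ and $X^2+1$ divides $F(0,X)$. If $\pm i$ are simple roots of $F(0,X)$, there are unique power series $g_1,g_2$ with $F(t,g_j(t))=0$, $g_1(0)=i$ and $g_2(0)=-i$. We call $F$ \emph{$(n,h)$-normal} if these roots are simple and the map
\begin{equation}\label{jet}
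V(h+2n)\longrightarrow\big(\C[t]/(t^M)\big)^2,\qquad P\longmapsto\big(P(t,g_1),P(t,g_2)\big)
\end{equation}
is surjective.

\begin{pro}\label{normal}
The $(n,h)$-normal polynomials form a non-empty Zariski open subset of $\mathcal V$.
\end{pro}

The Taylor coefficients of $g_1,g_2$ are regular functions on the open set where $\partial_XF(0,\pm i)\ne0$. So normality is an open condition, and it is enough to find one example. Up to a change of coordinates, this will be
\begin{equation}\label{model}
\begin{cases}
F=X^k-u,\quad u=t^D-1,\quad g_1=u^{1/k},\quad g_2=e^{2\pi i/k}g_1, &\text{if }k\ge3;\\
F=(X-u)(X-2u),\quad u=t^{D/2},\quad g_1=u,\quad g_2=2u, &\text{if }k=2.
\end{cases}
\end{equation}
Until the end of this subsection, $F,g_1,g_2$ are given by \eqref{model}, and $t$ ranges over an open disc $O$ on which $u\ne0$.

The polynomial $F$ is monic in $X$ and has degree $D$ in $t$. It is irreducible if $k\ge3$. In both cases, $P\in\KK[X]$ vanishes at $g_1$ and $g_2$ exactly when $F\mid P$. By Lemma \ref{heights}(1),
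\begin{equation}\label{multiples}
\hgt\Gamma\ge D\dim\Gamma\quad\text{if $\Gamma$ consists of multiples of $F$.}
\end{equation}
For a subspace $\Gamma\subset\KK[X]_{\le n}$ with basis $Q_1,\dots,Q_r$, let $\kappa(\Gamma)\in\{0,1,2\}$ be the rank of the $r\times2$ matrix $(Q_l(t,g_j))$ over the meromorphic functions on $O$. The case $\kappa=1$ is the function field form of the obstruction described in the introduction.

\begin{lem}\label{star}
Suppose that $\kappa(\Gamma)=1$ and $\dim\Gamma=r$. Then the image of $\Gamma$ in $\KK[X]/(F)$ has dimension one, and
$$2\hgt\Gamma\ge(2r-n-1)D .$$
\end{lem}

\begin{proof}
We work in $\KK[X]_{\le n+1}$, where $\hgt(X\Gamma)=\hgt\Gamma$. Suppose that
\begin{equation}\label{easy}
\Gamma\cap X\Gamma\text{ consists of multiples of }F\qquad\text{and}\qquad\dim(\Gamma+X\Gamma)\le n+1 .
\end{equation}
Then $\dim(\Gamma\cap X\Gamma)\ge2r-n-1$, and the inequality follows from \eqref{multiples} and Lemma \ref{heights}(2).

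\smallskip
\noindent\textbf{Case I.} $k\ge3$. Pick $Q\in\Gamma$ not divisible by $F$. For $P\in\Gamma$ we have $P(g_1)/Q(g_1)=P(g_2)/Q(g_2)$. The map $g_1\mapsto g_2$ generates the Galois group of $\KK(g_1)/\KK$, so this quotient lies in $\KK$. Hence the images of $\Gamma$ and $X\Gamma$ in $\KK(g_1)$ are two distinct lines. The image of $\KK[X]_{\le n+1}$ has dimension at least three, so \eqref{easy} holds.

\smallskip
\noindent\textbf{Case II.} $k=2$. Now $g_1,g_2\in\KK$, so the first assertion is clear. Moreover, $\Gamma$ lies in the kernel $\Sigma\subset\KK[X]_{\le n}$ of a form
$$\ell(P)=aP(u)+bP(2u),\qquad a,b\in\C[t]\text{ not both zero}.$$
If $ab=0$, then all of $\Gamma$ is divisible by the same linear factor of $F$. So $2\hgt\Gamma\ge rD$, which suffices.

Assume that $ab\ne0$. Then $\ell(P)=\ell(XP)=0$ forces $F\mid P$. Thus $\Sigma\cap X\Sigma$ has the basis $XF,\dots,X^{n-2}F$, and its height is $(n-2)D$. In view of \eqref{easy} we may assume that $\Gamma+X\Gamma=\KK[X]_{\le n+1}$. Then $\dim(\Gamma\cap X\Gamma)=2r-n-2$, and the modular law gives
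$$\Gamma+(\Sigma\cap X\Gamma)=\Sigma,\qquad X\Gamma+(\Sigma\cap X\Sigma)=X\Sigma .$$
Two applications of Lemma \ref{heights}(2) yield
\begin{align*}
\hgt(\Gamma\cap X\Gamma)+\hgt\Sigma&\le\hgt\Gamma+\hgt(\Sigma\cap X\Gamma),\\
\hgt(\Sigma\cap X\Gamma)+\hgt\Sigma&\le\hgt\Gamma+(n-2)D .
\end{align*}
Adding them and using \eqref{multiples}, we get $2\hgt\Gamma\ge(2r-2n)D+2\hgt\Sigma$.

It remains to show that $\hgt\Sigma\ge(n-1)D/2$. The coefficients of $\ell$ are $\ell_j=(a+2^jb)u^j$ for $0\le j\le n$. If $a+b=0$, their height is exactly $(n-1)D/2$. Otherwise put $e=\max\{\deg a,\deg b\}$. The greatest common divisor of the $\ell_j$ divides $a+b$, so its degree is at most $e$. One of $\ell_{n-1},\ell_n$ has degree at least $e+(n-1)D/2$. This gives the bound.
\end{proof}

Let $\MM$ be the field of meromorphic functions of a new variable $\tau\in O$. For $J\ge0$, let $W(J)$ be the $\MM$-space of those $P\in\MM[t,X]$ with $\deg_tP\le h$ and $\deg_XP\le n$ which satisfy
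\begin{equation}\label{van}
\partial_t^{\,l}\big[P(\tau;t,g_j(t))\big]\Big|_{t=\tau}=0\qquad(0\le l<J,\ j=1,2).
\end{equation}

\begin{lem}\label{zero}
Every element of $W(M+n+1)$ is divisible by $F$.
\end{lem}

\begin{proof}
Suppose not. The $\MM(t)$-spans of
$$W(M+n+1)\subset W(M+n)\subset\dots\subset W(M)$$
are $n+2$ non-zero subspaces of a space of dimension $n+1$. So $W(J)$ and $W(J-1)$ have the same span for some $J$ with $M+1\le J\le M+n+1$. Differentiating \eqref{van} shows that $\partial_\tau W(J)\subset W(J-1)$. Hence this span is stable under $\partial_\tau$. Its reduced echelon basis is then annihilated by $\partial_\tau$, and so has entries in $\KK$. The span is therefore generated by a subspace $\Gamma\subset\KK[X]_{\le n}$ which does not depend on $\tau$. Put $r=\dim\Gamma$ and $\kappa=\kappa(\Gamma)$. Our assumption gives $\kappa\ge1$.

Choose a basis $P_1,\dots,P_r\in W(J)$ of the span. If $h>D$, include in it the polynomials $X^lF$ for $0\le l<\sigma$. Let $Q_1,\dots,Q_r$ be as in Lemma \ref{heights}(1). Since their maximal minors are coprime, the matrix $\mathbf T$ expressing the $P_l$ in terms of the $Q_l$ has entries in $\MM[t]$. Comparing exterior products, we find
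$$\deg_t\det\mathbf T\le rh-\sigma(h-D)^+-\hgt\Gamma .$$

Give $\tau$ a value in $O$ at which all coefficients are finite, $\det\mathbf T$ remains a non-zero polynomial, and the matrix $\mathbf Q=(Q_l(t,g_j(t)))$ has rank $\kappa$ at $t=\tau$. This excludes only a discrete set. By \eqref{van}, the product $\mathbf{TQ}$ vanishes to order $J$ at $\tau$. Complete $\kappa$ independent columns of $\mathbf Q$, by constant columns, to a matrix invertible at $\tau$. Taking determinants shows that $\det\mathbf T$ vanishes there to order at least $\kappa J$. Thus
\begin{equation}\label{kJ}
\kappa J\le rh-\sigma(h-D)^+-\hgt\Gamma .
\end{equation}

We claim that $2J\le S$. If $\kappa=2$, this is immediate from $r\le n+1$. If $\kappa=1$ and $h\le D$, then \eqref{kJ} and Lemma \ref{star} give
$$2J\le2rh-(2r-n-1)^+D\le(n+1)h=S .$$
If $\kappa=1$ and $h>D$, then $\Gamma$ contains all multiples of $F$ of degree at most $n$. Lemma \ref{star} gives $r=\sigma+1$ and
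$$2J\le2h+(n-1)D\le(n+1-\sigma)h+\sigma D=S,$$
because $n+1-\sigma\ge2$. The claim contradicts $J\ge M+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
By Lemma \ref{zero}, the system \eqref{van} with $J=M+n+1$ has rank
$$(n+1)(h+1)-\sigma(h-D+1)^+\ge S+2$$
over $\MM$. It has $2J\le S+2n+2$ equations. Fix a value of $\tau$ at which the rank does not drop, and let $I(h')$ be the image of $V(h')$ in $\big(\C[t]/((t-\tau)^{J})\big)^2$. Then $I(h)$ has codimension at most $2n$.

We have $I(h'+1)=I(h')+tI(h')$. So if $I(h'+1)=I(h')$, then $I(h')$ is a $\C[t]$-module containing $(1,1)$ and $(g_1,g_2)$. As $g_1(\tau)\ne g_2(\tau)$, it is then the whole space. Consequently $I(h+2n)$ is the whole space, and the same holds modulo $(t-\tau)^M$.

Finally, translate $\tau$ to $0$ and make the affine change of $X$ which takes $g_1(\tau),g_2(\tau)$ to $i,-i$. These changes preserve all the degree bounds, and they turn $F$ into a normal element of $\mathcal V$.
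\end{proof}

\subsection{Algebraic numbers with typical behaviour}
From now on, $\Omega$ is a fixed closed disc in the open upper half-plane.

\begin{pro}\label{main}
Let $n_0\ge k\ge2$ and $A\ge1$ be integers, and let $0<\eps<1/10$. There is a constant $C$, depending only on $n_0,k,A,\eps$ and $\Omega$, with the following property. For each compact set $\cK\subset\Omega$ of positive measure there is $c>0$ such that, for arbitrarily large $Y$, there is a probability measure $\nu$ whose support is a finite set $\cA$ of algebraic numbers of degree $k$, and the following statements hold.
\begin{itemize}
\item[\rm(1)] Every $\alpha\in\cA$ satisfies
$$\dist(\alpha,\cK)\le Y^{-1/2},\qquad Y^{1-\eps}\le H(\alpha)\le Y,\qquad|P_\alpha'(\alpha)|\ge cH(\alpha).$$
\item[\rm(2)] If $\alpha\in\cA$, $2\le n\le n_0$, $P\in\cP_n$, $H(P)\le Y^A$ and $P(\alpha)\ne0$, then
$$|P(\alpha)|\ge cH(P)^{-(n-1)/2-\eps}.$$
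\item[\rm(3)] Distinct points of $\cA$ are at distance at least $cY^{-(k+1)/2-\eps}$.
\item[\rm(4)] For all $z\in\C$ and $r\ge0$,
$$\nu(B(z,r))\le\frac{Cr^2}{\cL(\cK)}+\big(r^2+Y^{-k-1}\big)^{1-4\eps}.$$
\end{itemize}
\end{pro}

\begin{proof}
By Theorem \ref{Spr} we may replace $\cK$ by a compact subset of at least half its measure on which
\begin{equation}\label{c0}
\gamma_{n,(n-1)/2+\eps}\ge c_0>0\qquad(2\le n\le n_0).
\end{equation}
Define
$$\theta=\frac{\eps}{2n_0},\quad\eta=\frac{\theta}{6n_0},\quad m=\Big\lceil\frac{2n_0^2}{\eta^2}\Big\rceil,\quad h_0=\Big\lceil\frac m\eta\Big\rceil,\quad D=2(n_0+1)h_0,\quad h_1=4AD .$$
Note that $\theta\le\eps/4$ and $\eps D\ge72n_0^2m$. Below, $2\le n\le n_0$ and $h_0\le h\le h_1$, and $\sigma,S,M$ are given by \eqref{SM}. In particular,
\begin{equation}\label{par}
M\le\frac{(n+1)h}2\le n_0h,\qquad\eta h\ge m\ge2n_0+2 .
\end{equation}
Let $L$ be an integer, large in terms of all the data including $\cK$. Implied constants depend only on $n_0,k,A,\eps,\Omega$.

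\smallskip
\noindent\textbf{Step 1: a family of curves.}
Call $F\in\mathcal V$ normal if it is $(n,h)$-normal for all the pairs $(n,h)$ above. By Proposition \ref{normal}, this holds outside the zero set of a non-zero polynomial $\Pi$ on $\mathcal V$. Write $F=\sum_{j=0}^Dt^jF_j(X)$. Fix integer polynomials $F_0,\dots,F_m$, independent of $\cK$ and $L$, such that $\Pi$ does not vanish identically in $F_{m+1},\dots,F_D$. Then $\pm i$ are simple roots of $F_0$.

Let $\cF$ be the set of those $F$ for which the coefficients of $F_{m+1},\dots,F_D$ lie in $\{0,\dots,L-1\}$. It has $L^{(k+1)(D-m)}$ elements. All but a proportion $O(1/L)$ of them are normal.

On the disc $|t|\le L^{-1/m}$, the coefficients of $F(t,X)-F_0(X)$ are $O(L^{-1/m})$. By Rouch\'e's theorem, for every $F\in\cF$ the branch $g_1$ is holomorphic on this disc, and it tends to $i$ uniformly as $L\to\infty$. The coefficients of $g_2$ are the complex conjugates of those of $g_1$.

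\smallskip
\noindent\textbf{Step 2: auxiliary polynomials.}
Let $F\in\cF$ be normal and fix $(n,h)$. Put $e=\lceil\eta h\rceil$ and $h'=h+2n+1+e$. By \eqref{par}, $h'\le(1+2\eta)h$. Let $W$ be the space of $P\in V(h')$ for which $P(t,g_1)$ and $P(t,g_2)$ vanish to order $M$ at $0$. We claim that $W$ contains integer polynomials $P_0,\dots,P_n$, linearly independent over $\KK$, whose coefficients are $O(L^{\eta h})$.

Since \eqref{jet} is surjective, for each $j\le n$ the space $W$ contains an element of $t^{h+2n+1}X^j+V(h+2n)$. These $n+1$ elements are independent over $\KK$. Given a proper subspace $\Gamma\subset\KK[X]_{\le n}$, one of them, say $P$, lies outside $\Gamma$. The span of $P,tP,\dots,t^eP$ over $\C$ lies in $W$ and meets $\Gamma$ only in $0$. Hence
\begin{equation}\label{codim}
W\cap\Gamma\ \text{ has codimension at least $e+1$ in $W$.}
\end{equation}

The space $W$ is defined by $2M$ rational linear equations. Their coefficients are the real and imaginary parts of the first $M$ Taylor coefficients of the functions $t^lg_1^j$. These are $O(L^{M/m})$ by Cauchy's estimate. By the recursion for the coefficients of $g_1$, they have a common denominator depending only on $F_0,n$ and $M$. So the lattice of integer points of $W$ has rank $R=\dim W$ and covolume $O(L^{2M^2/m})$. Its successive minima are at least $1$. By Minkowski's second theorem, the first $R-e$ of them are
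$$\ll L^{2M^2/(m(e+1))}\le L^{2n_0^2h/(m\eta)}\le L^{\eta h}.$$
Independent vectors realizing these minima span a subspace of codimension $e$ in $W$. By \eqref{codim} they span $\KK[X]_{\le n}$ over $\KK$. This proves the claim.

The determinant of $P_0,\dots,P_n$ is a non-zero polynomial in $t$ of degree $O(1)$. So for each normal $F$ there are only $O(1)$ integers $N$ such that, for some $(n,h)$, this determinant vanishes at $1/N$. By averaging, we can fix an integer $N\in(L,2L]$ such that all but a proportion $O(1/L)$ of the $F\in\cF$ are normal and have all their determinants non-zero at $1/N$. Call these $F$ \emph{regular}. Put
$$Y=N^{D+km+1}\le N^{2D}.$$

\smallskip
\noindent\textbf{Step 3: the numbers $\alpha$.}
For $F\in\cF$ put $\beta=g_1(1/N)$ and $F^*(X)=N^DF(1/N,X)\in\Z[X]$. Then
\begin{equation}\label{Fstar}
F^*(\beta)=0,\qquad H(F^*)\asymp|(F^*)'(\beta)|\asymp N^D .
\end{equation}
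The map $F\mapsto F^*$ is injective, by uniqueness of expansions in base $N$. Each coefficient of $F^*$ lies in a fixed interval of length $N^{D-m}$. If $\beta_0$ denotes the value of $\beta$ when $F_{m+1}=\dots=F_D=0$, then $|\beta-\beta_0|\ll N^{-m}$ for all $F\in\cF$.

Consider the pairs $(a,b)\in N^{-m}\Z^2$ with $\dist(a+b\beta_0,\Omega)\le N^{-m}$. Since $\beta_0$ is close to $i$, they satisfy $|a|\ll1$ and $b\asymp1$. To the triple $(a,b,F)$ we attach the non-real number
$$\alpha=a+b\beta .$$
There is a constant $1\le C_0\ll1$ such that $B(\alpha,N^{-D})$ always lies in the disc $U_{a,b}=B(a+b\beta_0,C_0N^{-m})$.

For fixed $(a,b)$ and $z\in\C$ we have
\begin{equation}\label{count}
\#\{F\in\cF\colon|\alpha-z|\le N^{-D}\}\ll N^{(k-1)(D-m)}\asymp N^{-2(D-m)}\#\cF .
\end{equation}
Indeed, for such an $F$ the point $y=(z-a)/b$ is close to $i$ and $|F^*(y)|\ll1$. So the coefficients of $X^2,\dots,X^k$ in $F^*$ determine the other two up to $O(1)$ choices.

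Call $(a,b)$ \emph{dense} if $\cL(U_{a,b}\setminus\cK)\le\delta N^{-2m}$. For a dense pair, integrate \eqref{count} over $U_{a,b}\setminus\cK$. This shows that $\dist(\alpha,\cK)>N^{-D}$ for at most a proportion $O(\delta)$ of the $F\in\cF$. Fix $\delta\gg1$ so that this proportion is at most $1/4$. By Lebesgue's density theorem, for large $L$ the points $z\in\cK$ with
$$\cL\big(B(z,2C_0N^{-m})\setminus\cK\big)\le\delta N^{-2m}$$
make up at least half of $\cK$. Each of them lies within $N^{-m}$ of some $a+b\beta_0$, and that pair is dense. So there are $\gg\cL(\cK)N^{2m}$ dense pairs.

Call a triple \emph{good} if $(a,b)$ is dense, $F$ is regular and $\dist(\alpha,\cK)\le N^{-D}$. We have shown that
\begin{equation}\label{good}
\#\{\text{good triples}\}\gg\cL(\cK)N^{2m}\#\cF .
\end{equation}
Let $\nu$ be the distribution of $\alpha$ when a good triple is chosen uniformly, and let $\cA$ be its support.

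\smallskip
\noindent\textbf{Step 4: specialization.}
Fix a good triple, a pair $(n,h)$ and $P\in\cP_n$. We claim that
\begin{equation}\label{key}
\max\big\{H(P),\ N^{(n+1)h/2}|P(\alpha)|\big\}>N^{(1-\theta)h},
\end{equation}
provided that $P(\alpha)\ne0$, or $n<k$, or $h\le D$.

For a real polynomial $Q$ of degree at most $n$, put $\|Q\|_*=\max\{H(Q),N^M|Q(\beta)|\}$. Replacing the two lowest coefficients of $Q$ by $N^M\re Q(\beta)$ and $N^M\im Q(\beta)$ is a linear map of determinant $N^{2M}\im\beta$. By Hadamard's inequality,
\begin{equation}\label{had}
\|Q_0\|_*\cdots\|Q_n\|_*\gg N^{2M}\quad\text{for linearly independent }Q_0,\dots,Q_n\in\cP_n .
\end{equation}

Since $F$ is regular, the integer polynomials $P_j^*=N^{h'}P_j(1/N,X)$ are linearly independent. Schwarz's lemma on the disc $|t|\le L^{-1/m}$ gives
$$|P_j(1/N,\beta)|\ll L^{\eta h}(L^{1/m}/N)^M\le N^{2\eta h-M}.$$
Hence $\|P_j^*\|_*\ll N^{(1+4\eta)h}$.

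Let $\sigma'=\sigma$ if $h>D$, and $\sigma'=0$ otherwise, so that $S=(n+1-\sigma')h+\sigma'D$. Put $\widetilde P(X)=N^{mn}P(a+bX)\in\cP_n$. By our proviso, $\widetilde P(\beta)\ne0$ or $\sigma'=0$. So $\widetilde P$ and the polynomials $X^lF^*$, $0\le l<\sigma'$, are linearly independent. The latter have norm $\ll N^D$ by \eqref{Fstar}. Complete this family to a basis with $n-\sigma'$ of the $P_j^*$. Since $2M\ge S-1$, inequality \eqref{had} gives
$$N^{h-1-4n\eta h}\ll\|\widetilde P\|_*\ll N^{mn}\max\{H(P),N^M|P(\alpha)|\}.$$
By \eqref{par}, $1+4n\eta h+mn<6n_0\eta h=\theta h$. This proves \eqref{key} for large $L$.

\smallskip
\noindent\textbf{Step 5: verification of (1)--(4).}
The integer polynomial $G(X)=(N^mb)^kF^*((X-a)/b)$ vanishes at $\alpha$. By \eqref{Fstar}, $H(G)\asymp|G'(\alpha)|\asymp N^{D+km}$. So $H(\alpha)\le Y$, by \eqref{mult}. If $\alpha$ had degree $n<k$, then $n\ge2$, and \eqref{key} with $P=P_\alpha$ and $h=h_1$ would give $H(\alpha)>Y$. Hence $\alpha$ has degree $k$, and $G$ is an integer multiple of $P_\alpha$. Taking $P=P_\alpha$, $n=k$ and $h=D$ in \eqref{key}, we get
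\begin{equation}\label{Hlow}
H(\alpha)>N^{(1-\theta)D}\ge Y^{1-\eps}.
\end{equation}
As $N^{-D}\le Y^{-1/2}$, this proves (1).

Let $P$ be as in (2). If $H(P)<N^{h_0}$, compare $\alpha$ with a nearest point of $\cK$. By \eqref{c0} and the choice of $D$,
$$|P(\alpha)|\ge c_0H(P)^{-(n-1)/2-\eps}-O\big(H(P)N^{-D}\big)\ge\tfrac12c_0H(P)^{-(n-1)/2-\eps}.$$
If $N^{h_0}\le H(P)\le Y^A$, take the least $h$ with $H(P)\le N^{(1-\theta)h}$. Then $h_0\le h\le h_1$ and $H(P)>N^{(1-2\theta)h}$. By \eqref{key},
$$|P(\alpha)|>N^{-((n-1)/2+\theta)h}\ge H(P)^{-(n-1)/2-n\theta/(1-2\theta)}\ge H(P)^{-(n-1)/2-\eps}.$$
This proves (2).

Let $\alpha\ne\alpha'$ lie in $\cA$. If they are not conjugate, apply (2) to $P_{\alpha'}$ and use $|P_{\alpha'}(\alpha)|\ll Y|\alpha-\alpha'|$. If they are conjugate, Taylor's formula gives $|P_\alpha'(\alpha)|\ll H(\alpha)|\alpha-\alpha'|$, and we apply (1). In both cases (3) follows after decreasing $c$.

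A disc of radius $N^{-D}$ meets $O(1)$ of the discs $U_{a,b}$. By \eqref{count} and \eqref{good}, its $\nu$-measure is $\ll N^{-2D}/\cL(\cK)$. By covering, this proves (4) for $r\ge N^{-D}$.

For smaller $r$ we bound the atoms of $\nu$. A given $\alpha$ arises from $O(1)$ pairs $(a,b)$. For each pair, $F$ is determined by the integer multiple $G$ of $P_\alpha$, for which \eqref{Hlow} leaves $O(N^{km+\theta D})$ choices. Hence, for large $L$,
$$\nu(\{\alpha\})\le N^{km+\theta D-(k+1)(D-m)}\le Y^{-k-1+\eps},$$
where we used $\theta\le\eps/4$ and $\eps D\ge72n_0^2m$. Together with (3), this gives
$$\nu(B(z,r))\le C_1Y^{3\eps}\big(r^2+Y^{-k-1}\big),$$
with $C_1$ independent of $L$. If $r<N^{-D}$, then $r^2+Y^{-k-1}\le2/Y$, and (4) follows for large $L$.
\end{proof}

Next we pass from $\alpha$ to a disc around it. For a real number $w\ge(k-1)/2$ put
\begin{equation}\label{vn}
v_n=\frac{n-1}2+\eps\quad(n<k),\qquad v_n=\max\Big\{\frac{n-1}2+\eps,\ \frac{w+1+2\eps}{1-\eps}-1\Big\}\quad(n\ge k).
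\end{equation}

\begin{lem}\label{disc}
In Proposition \ref{main}, let $A\ge n_0(w+2)$ and $\rho=Y^{-w-1-2\eps}$. There is $c_1>0$, independent of $Y$, such that
$$\|P\|_{B(\alpha,\rho)}\ge c_1H(P)^{-v_n}\qquad(\alpha\in\cA,\ 2\le n\le n_0,\ P\in\cP_n).$$
\end{lem}

\begin{proof}
Write $U=B(\alpha,\rho)$. Implied constants are independent of $Y,\alpha$ and $P$. If $H(P)>Y^A$, then $\|P\|_U\gg\rho^nH(P)\ge1$. Together with Proposition \ref{main}(2), this settles every $P$ with $P(\alpha)\ne0$.

If $P(\alpha)=0$, then $n\ge k$ and $P=P_\alpha^eR$, where $R\in\cP_n$ and $R(\alpha)\ne0$. By Cauchy's estimate and Proposition \ref{main}(1),
$$\|P_\alpha\|_U\ge\rho|P_\alpha'(\alpha)|\gg H(\alpha)^{-v_n}.$$
The bound for $P$ now follows from \eqref{mult}.
\end{proof}

\subsection{A Cantor subset}\label{cantor}
Let $\bw$ be admissible. Since $\cE(\bw)$ is invariant under complex conjugation, it suffices to find uncountably many of its points in $\Omega$.

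\subsubsection{Parameters}
List as $(d_l,\lambda_l)_{l\ge1}$ all pairs in which $d\ge2$ is an integer and $\lambda>\omega_d$ is rational. Put $\gamma_l=\gamma_{d_l,\lambda_l}$. If $\omega_2=\infty$, the list is empty and all conditions involving it are void.

Let $(k_j)_{j\ge1}$ be a sequence of integers $\ge2$ in which each such integer occurs infinitely often. At stage $j$ we use Proposition \ref{main} and Lemma \ref{disc} with
$$k=k_j,\qquad w=u_j:=\min\{\omega_{k_j},k_j+j\},\qquad n_0=\max\{k_j,d_1,\dots,d_j\},$$
with $A=\lceil n_0(w+2)\rceil$, and with $\eps=\eps_j<1/(j+10)$ so small that the exponents \eqref{vn} satisfy
\begin{equation}\label{slack}
v_{d_l}<\lambda_l\qquad(1\le l\le j).
\end{equation}
This is possible because, by admissibility, the limit of $v_n$ as $\eps\to0$ is at most $\omega_n$. Let $C_j$ be the constant $C$ of Proposition \ref{main} for these parameters. All the $C_j$ are fixed before the construction starts.

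\subsubsection{Fundamental discs}
We construct finite families of closed discs, called fundamental discs of order $j=0,1,\dots$. A disc $U$ of order $j$ has a radius $\rho(U)$. It carries a compact subset $\cK(U)$ of its interior and positive numbers $b_1,\dots,b_j$ such that
\begin{equation}\label{ind}
\cL(\cK(U))\ge\tfrac12\cL(U),\qquad\inf_{\cK(U)}\gamma_l>b_l\quad(1\le l\le j).
\end{equation}
The numbers $b_l$ are passed on unchanged to all descendants of $U$. The only disc of order $0$ is $\Omega$, with any suitable $\cK(\Omega)$.

Let $U$ have order $j-1$. Apply Proposition \ref{main} to $\cK(U)$ with the parameters of stage $j$ and a large $Y$, and call the resulting measure $\nu_U$. The children of $U$ are the discs
$$U'=B(\alpha,\rho),\qquad\alpha\in\cA,\quad\rho=Y^{-u_j-1-2\eps_j}.$$
Choose $\lambda_l'\in(v_{d_l},\lambda_l)$ for $l\le j$, as \eqref{slack} allows. By Lemma \ref{disc}, and Lemma \ref{transfer} with $\delta=1/(4j)$, the interior of $U'$ contains a compact set $\cK(U')$ of at least half its measure on which
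$$\gamma_{d_l,\lambda_l'}\ge c'\qquad(1\le l\le j).$$
Here $c'>0$ does not depend on $Y$ or $\alpha$. Put $b_j=c'/2$.

We check \eqref{ind} for $U'$. It is clear for $l=j$, so let $l<j$. For $z\in\cK(U')$ and $P\in\cP_{d_l}$,
$$|P(z)|H(P)^{\lambda_l}\ge c'H(P)^{\lambda_l-\lambda_l'}.$$
The right side is at least $2b_l$ outside a finite set of polynomials which does not depend on $Y$. For each $P$ in that set, the left side exceeds $b_l$ on a fixed compact neighbourhood of $\cK(U)$, by \eqref{ind} and continuity. If $Y$ is large, this neighbourhood contains $U'$. So \eqref{ind} holds for $U'$.

Recall that $u_j+1\ge(k_j+1)/2$. By parts (1), (3) and (4) of Proposition \ref{main}, we may also take $Y$ so large that the following hold.
\begin{itemize}
\item[\rm(a)] The discs $B(\alpha,2\rho)$, $\alpha\in\cA$, are pairwise disjoint and contained in $U$, and there are at least two of them.
\item[\rm(b)] $H(\alpha)\ge j$ and $\rho\le H(\alpha)^{-u_j-1}$ for all $\alpha\in\cA$.
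\item[\rm(c)] $\rho\le(C_{j+1}+2)^{-j}$.
\end{itemize}
Let $E$ be the set of points which lie in a fundamental disc of every order. By (a) and (c), it is a Cantor set.

\subsubsection{Exponents of the points of $E$}
Let $\xi\in E$ be transcendental, and let $U_j$ be the disc of order $j$ containing it. Then $\xi$ is a limit of points $z_j\in\cK(U_j)$. As the set $\{\gamma_l\ge b_l\}$ is closed, \eqref{ind} gives $\gamma_l(\xi)>0$ for every $l$. Hence $w_n(\xi)\le\omega_n$ for all $n\ge2$.

Fix $n\ge2$. For the infinitely many $j$ with $k_j=n$, the centre $\alpha_j$ of $U_j$ has degree $n$. By (b), $H(\alpha_j)\ge j$ and $|\xi-\alpha_j|\le H(\alpha_j)^{-u_j-1}$. Along these $j$ we have $u_j\to\omega_n$. Therefore
$$\omega_n\le w_n^*(\xi)\le w_n(\xi)\le\omega_n .$$
So all but countably many points of $E$ belong to $\cE(\bw)$. Together with \eqref{nec}, this proves Theorem \ref{thm1}.\qed

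\section{Proof of Theorem \ref{thm2}}

Put $s_{\bw}=\inf_{n\ge2}(n+1)/(\omega_n+1)$. Admissibility gives $s_{\bw}\le2$.

\subsection{The upper bound}
Fix $n\ge2$ and $0<w<\omega_n$. Each point of $\cE(\bw)$ lies in infinitely many of the discs $B(\alpha,H(\alpha)^{-w-1})$ with $\deg\alpha\le n$. There are $O(2^{l(n+1)})$ such $\alpha$ with $2^l\le H(\alpha)<2^{l+1}$, and
$$\sum_{l\ge0}2^{l(n+1)}2^{-ls(w+1)}<\infty\qquad\text{if }s>\frac{n+1}{w+1}.$$
So $\dim_H\cE(\bw)\le(n+1)/(w+1)$. Letting $w\to\omega_n$ and taking the infimum over $n$, we obtain $\dim_H\cE(\bw)\le s_{\bw}$.

\subsection{The lower bound}
It suffices to show that the set $E$ of Subsection \ref{cantor} has dimension at least $s_{\bw}$. We may assume that $s_{\bw}>0$, and we fix $0<s<s_{\bw}$. We use the mass distribution principle in the following form.

\begin{lem}[see {\cite[Chapter 4]{Fa}}]\label{mdp}
Let $\mu$ be a probability measure on a compact set $E$. If $\mu(B(z,r))\le Cr^{s}$ for all $z\in E$ and all $r$ below a fixed positive bound, then $\dim_HE\ge s$.
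\end{lem}

\subsubsection{A measure on $E$}
Put $\mu(\Omega)=1$. If $U'$ is the child of $U$ with centre $\alpha$, put
$$\mu(U')=\mu(U)\,\nu_U(\{\alpha\}).$$
These masses are consistent, so they define a probability measure $\mu$ on $E$.

\subsubsection{The measure of a fundamental disc}
Since $u_j\le\omega_{k_j}$ and $\eps_j\to0$, for all large $j$ we have
$$2(1-4\eps_j)\ge s,\qquad(1-4\eps_j)\frac{k_j+1}{u_j+1+2\eps_j}\ge\frac{1-4\eps_j}{1+2\eps_j}\,s_{\bw}\ge s .$$
Let $U'$ have such an order $j$, and let $Y$ be the parameter used to construct it. Proposition \ref{main}(4) with $r=0$ gives
\begin{equation}\label{fund}
\mu(U')\le Y^{-(k_j+1)(1-4\eps_j)}\le\rho(U')^s .
\end{equation}

\subsubsection{The measure of a general disc}
Let $z\in E$ and let $r$ be small. There are fundamental discs $U\supset U'$ containing $z$, of orders $j-1$ and $j$, such that
$$\rho(U')\le r<\rho(U).$$
Each order has only finitely many discs, so $j\to\infty$ as $r\to0$, uniformly in $z$.

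By (a), the disc $B(z,r)$ meets no disc of order $j-1$ other than $U$. The children of $U$ which it meets have their centres in $B(z,2r)$. By Proposition \ref{main}(4), \eqref{ind}, and \eqref{fund} for both $U$ and $U'$,
\begin{align*}
\mu(B(z,r))&\le\mu(U)\,\nu_U(B(z,2r))\\
&\le\rho(U)^s\Big(3C_j\frac{r^2}{\rho(U)^2}+5r^s\Big)\le(3C_j+5)\,r^s .
\end{align*}
Condition (c) for $U$ gives $C_j+2\le r^{-1/(j-1)}$. Hence $\mu(B(z,r))\le3r^{s-1/(j-1)}$.

Lemma \ref{mdp} now applies with any exponent below $s$. Letting $s\to s_{\bw}$, we conclude that $\dim_H\cE(\bw)\ge\dim_HE\ge s_{\bw}$.\qed

\end{document}
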